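# An inverse theorem beyond doubling two for arbitrary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kneser's theorem describes the finite sets of doubling less than 2 in abelian groups, and Hamidoune and DeVos extended this description to all groups. We pass the threshold 2 in arbitrary groups. There are effective constants $c,C>0$ such that every finite set $A$ with $|A^2|\le(2+c)|A|$ is covered by $C$ cosets of a subgroup of order at most $3|A|$, or by a cyclic or dihedral progression whose length satisfies a best possible bound. An asymmetric version determines the order of a function introduced by Böröczky, Pálfy and Serra for torsion-free groups: it is quadratic, where the known upper bound had degree six.

The proof adapts two ideas from the approximate cactus theorem of Bourneuf, Carmesin, Kurkofka and Planken. A three-dimensional corner diagram shows that nearby translates of $A$ are arranged almost linearly. A two-ended covering turns this local pattern into an exact quotient of the group.

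## 1. Introduction

Kneser's theorem [Kne] implies that a finite subset $A$ of an abelian group with $|A^2|\le(2-\delta)|A|$ lies in $O(1/\delta)$ cosets of a finite subgroup of size $O(|A|)$. Hamidoune [Ham13] proved the same for all groups, and DeVos [DeV] classified all pairs with $|AB|<|A|+|B|$.

At doubling 2, long progressions appear and the problem changes. Deshouillers and Freiman [DF] passed this threshold in cyclic groups, reaching $2.04$, and Lev [Lev] reached $9/4$. For arbitrary groups, the theorem of Breuillard, Green and Tao [BGT] covers every doubling constant, but its bounds are ineffective. To our knowledge, no effective description was known for any constant above 2, even in torsion-free groups. We give one.

**Theorem 1.1** (Version for one set). *There are effectively computable constants $c,C>0$ with the following property. Let $A$ be a finite nonempty subset of a group with $|A^2|\le(2+c)|A|$. Put $G=\langle AA^{-1}\rangle$ and $k=|A^2|-|A|$. Then at least one of the following holds.*

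*(i) $A$ is covered by at most $C$ left cosets, or by at most $C$ right cosets, of a subgroup of order at most $3|A|$.*

*(ii) $G$ has a finite normal subgroup $N$ and an element $g$ such that $G/N$ is either cyclic and generated by $gN$ (put $e=1$), or dihedral with rotation subgroup generated by $gN$ (put $e=2$). Moreover, $A$ is covered by $e$ sets of the form $\{1,g,\dots,g^\ell\}Nx$, where*
$$e\,\ell\,|N|\le k.$$

If $1\in A$, then $AB\setminus B$ separates $B$ from the rest of the Cayley digraph of $A$. Our main result assumes only that this digraph has a separation with two large sides whose order is not much more than $|A|$.

**Theorem 1.2** (Main theorem). *Let $c,C$ be as above, and let $A$ be a finite generating set of a group $G$ with $1\in A$. Let $B\subseteq G$ be finite with $|B|\ge|A|/2$ and $|G\setminus AB|\ge|A|/2$. If $k:=|AB|-|B|$ is at most $(1+c)|A|$, then (i) or (ii) of Theorem 1.1 holds.*

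The set $B$ may be arbitrarily large, and $G$ may be finite or infinite.

### 1.1. Examples and the need for two outcomes

Any subset of density above $1/2$ in a finite group has doubling below 2, so outcome (i) is needed.

The set $\{0,\dots,\ell\}\times N$ in $\mathbb Z\times N$ attains the bound in (ii) with $e=1$. The ball of radius $2j$ in the infinite dihedral group, with respect to two generating involutions, has $4j+1$ elements and its square has $8j+1$. It attains the bound with $e=2$ and $\ell=2j$.

Two parallel rows of equal length in $\mathbb Z^2$ satisfy $|A^2|=3|A|-3$, so necessarily $c<1$. Finally, $B=\{1\}$ gives $k=|A|-1$ for every $A$, so Theorem 1.2 needs a lower bound on $|B|$.

### 1.2. Applications and perspectives

Böröczky, Pálfy and Serra [BPS] studied the least number $f(r)$ with the following property. If $A,B$ are finite subsets of a torsion-free group, $A$ lies in no left coset of a cyclic subgroup and $|B|>f(r)$, then $|AB|>|A|+|B|+r$. They proved $f(r)\le32(r+3)^6$ and showed that $f$ is at least quadratic. They also conjectured that a linear bound suffices when $A=B$. We settle both questions with effective constants.

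**Corollary 1.3.** *Let $A,B$ be finite subsets of a torsion-free group, and put $m=\min\{|A|,|B|\}$.*

*(a) If $m>C$ and $|AB|\le|A|+|B|+cm$, then $A$ lies in a left coset and $B$ in a right coset of one cyclic subgroup.*

*(b) $f(r)=\Theta(r^2)$.*

Freiman's conjecture, recorded in [BPS], predicts a progression structure in torsion-free groups whenever $|A^2|\le3|A|-4$. We do not reach that range. Our constant $c$ is very small, and we have not tried to optimise it.

### 1.3. Related work

Bourneuf, Carmesin, Kurkofka and Planken [BCKP] show that the minimum vertex-separations of a graph have a cactus structure up to bounded error. They prove that three heavily crossing separations cross only two-dimensionally, and they assemble such crossings into a cycle by passing to a two-ended covering. Sections 5 and 6 apply these two ideas to near-minimum cuts of a Cayley graph. We use none of their theorems. For minimum edge-cuts, the three-set count goes back to the classical cactus theorem [DKL].

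DeVos and Mohar [DM] obtained ring-like structure, and cyclic or dihedral quotients, from small separations of vertex-transitive graphs. They need sides of size cubic in the order of the separation, whereas our sides may be as small as half that order.

For connected compact groups, inverse theorems near doubling 2 are due to Tao [Tao] in the abelian case and to Jing and Tran [JT] in general. We borrow from Tao the plan of shrinking one set to obtain linear growth. From Jing and Tran we borrow the plan of building a homomorphism from an almost linear pseudometric. They obtain linearity from torus subgroups, which are not available here.

Section 3 uses Hamidoune's atoms [Ham96], and Lemma 4.3(b) is an inequality of Pollard's type [Pol]. The index in Lemma 6.3 is a standard tool for two-ended groups. The final count in Section 7 imitates the reduction modulo the diameter used by Lev and Smeliansky [LS].

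## 2. An overview of the proof

### 2.1. Terminology

A *coset* of $H$ is a set $xHy$; it is a left coset of a conjugate of $H$. A finite set $Y\subseteq G$ has a *left norm* $g\mapsto|gY\setminus Y|$ and a *right norm* $g\mapsto|Yg\setminus Y|$. Inverting $Y$ interchanges them. Each norm $\nu$ satisfies $\nu(1)=0$, $\nu(g^{-1})=\nu(g)$ and $\nu(gh)\le\nu(g)+\nu(h)$, as well as
$$\sum_{g\in G}(|Y|-\nu(g))=|Y|^2,\qquad \sum_{g\in G}(|Y|-\nu(g))^2=E(Y).\tag{2.1}$$
Here $E(Y)\le|Y|^3$ counts the solutions of $y_1y_2^{-1}=y_3y_4^{-1}$ in $Y$. Both norms give the same number, because this equation is equivalent to $y_3^{-1}y_1=y_4^{-1}y_2$.

**Setting 2.1.** Let $\varepsilon>0$ be a sufficiently small constant, and put $\theta=\varepsilon^8$ and $c=\theta^5$. Let $G,A,B,k$ be as in Theorem 1.2, and put $n=|A|$ and $s=\varepsilon n$.

We work in this setting until Section 8. Constants implied by $O(\cdot)$ are absolute, effective and independent of $\varepsilon$.

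We call $A$ *aperiodic* if no coset of a subgroup of order at most $3n$ contains more than $cn$ elements of $A$. Applied to the trivial subgroup, this gives $cn\ge1$.

### 2.2. Strategy

**Step 1: Shrinking the partner (Section 3).** Uncrossing replaces $B$ by a small set whose boundary is no larger. This also gives outcome (i) when $A$ is not aperiodic.

**Step 2: Linear growth (Section 4).** If $A$ is aperiodic, then balls of radius $u$ in either norm of $A$ have about $2u$ elements.

**Step 3: Analysing how translates cross (Section 5).** It follows that the right translates of $A$ are near-minimum cuts of an auxiliary Cayley graph. Their corner diagram shows that, of any three nearby translates, one lies almost between the other two.

**Step 4: Finding the covering (Section 6).** We correct this approximate local line to an exact local homomorphism into the isometry group of $\mathbb Z$. Its graph generates a two-ended group that covers a subgroup of $G$.

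**Step 5: Folding back (Section 7).** The set $A$ lifts to an almost full interval of the covering, where an exact count gives outcome (ii).

Section 8 deduces the results of the introduction.

## 3. Small partners

The goal of this section is the following statement.

**Key Lemma 3.1.** *For $0<t\le n/2$ there are $A'\in\{A,A^{-1}\}$ and $X\subseteq G$ with*
$$t\le|X|\le160n\qquad\text{and}\qquad|A'X|\le|X|+k.$$
*If $A$ is aperiodic and $t\ge cn$, then also $|X|\le2100\sqrt{tn}$.*

*Proof.* Call a finite set $Y$ *broad for $A'$* if $|Y|\ge t$ and $|G\setminus A'Y|\ge t$. Its *order* $|A'Y|-|Y|$ is submodular in $Y$ and invariant under right translation. The set $B$ is broad for $A$.

Choose $A'\in\{A,A^{-1}\}$ and a set $X$ that is broad for $A'$, so that the order $\kappa$ of $X$ is minimum and, subject to this, $|X|$ is minimum. Then $\kappa\le k\le2n$. Let $H=\{y:Xy=X\}$.

**Claim 1.** *If $y\notin H$, then $|X\cap Xy|<t$.*

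Suppose that $|X\cap Xy|\ge t$. Then $X\cap Xy$ is broad and has order at least $\kappa$. By submodularity, $X\cup Xy$ has order at most $\kappa$.

This union is broad, which is clear if $G$ is infinite. If $G$ is finite, put $X^*=G\setminus A'X$. Since $A'^{-1}X^*$ avoids $X$, the set $X^*$ is broad for $A'^{-1}$ and has order at most $\kappa$. Hence $|X^*|\ge|X|$, and
$$|G\setminus A'(X\cup Xy)|\ge|G|-(2|X|-t)-\kappa=|X^*|-|X|+t\ge t.$$
So the union and the intersection both have order exactly $\kappa$. The minimality of $|X|$ gives $Xy=X$. ◇

Claim 1 and (2.1) give
$$E(X)\le(|H|+t)|X|^2.\tag{3.1}$$
As $A'$ contains $1$ and generates $G\ne X$, we have $X\subsetneq A'X$. Both sets are unions of left cosets of $H$, so $|H|\le\kappa\le2n$.

**Claim 2.** $|X|\le160n$.

Suppose not, and put $U=A'^{-1}A'$. For $a,a'\in A'$ we have $|a'X\setminus aX|\le\kappa$. Thus every $g\in U^{40}$ satisfies $|gX\setminus X|\le80n\le|X|/2$. Hence $E(X)\ge|U^{40}||X|^2/4$, and (3.1) gives $|U^{40}|\le12n$.

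In particular $U^{40}\ne G$, so some element has word length $39$ with respect to $U$. The prefixes of lengths $0,3,\dots,39$ of a shortest word for it give $14$ disjoint left translates of $U$ inside $U^{40}$. So $|U^{40}|\ge14n$, a contradiction. ◇

Therefore $|A'X|\le162n$. Now let $A$ be aperiodic and $t\ge cn$. For $x\in X$, the set $A'x$ lies in at most $162n/|H|$ left cosets of $H$. So some coset of $H$ contains at least $|H|/162$ elements of $A'$, and thus $|H|\le162cn\le162t$.

Count the solutions of $ax=a'x'$ with $a,a'\in A'$ and $x,x'\in X$. Two applications of Cauchy–Schwarz and (3.1) give
$$\frac{n^2|X|^2}{|A'X|}\le\sum_g|A'\cap A'g|\,|X\cap gX|\le\sqrt{E(A)E(X)}\le n^{3/2}|X|\sqrt{163t}.$$
Hence $|X|\le162\sqrt{163}\sqrt{tn}\le2100\sqrt{tn}$. ∎

**Corollary 3.2.** *If $A$ is not aperiodic, then outcome (i) holds with $C=10^5/c$.*

*Proof.* Take $A'$ and $X$ for $t=n/2$. There is a subgroup $H$ of order at most $3n$ with a left coset that meets $A'$ in a set $A_0$ of size greater than $cn$.

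The sets $A_0x\subseteq A'X$ are disjoint for $x\in X$ in distinct right cosets of $H$. So $X$ meets at most $162/c$ right cosets, and one of them meets $X$ in a set $X_0$ of size at least $cn/324$.

The sets $aX_0\subseteq A'X$ are disjoint for $a\in A'$ in distinct left cosets of $H$. So $A'$ meets at most $162\cdot324/c$ left cosets. ∎

From now until Section 8, we assume that $A$ is aperiodic.

## 4. Balls grow linearly

Given a norm $\nu$ of a set $Y$ of size $m$, define
$$V(u)=|\{g:\nu(g)\le u\}|,\qquad I(x)=\int_0^xV(u)\,du=\sum_g\max\{x-\nu(g),0\}$$
for $0\le u<m$ and $0\le x\le m$. By (2.1),
$$I(m)=m^2,\qquad 2\int_0^mI(x)\,dx=E(Y),\qquad V(u)\le\frac{m^2}{m-u}.\tag{4.1}$$

**Key Lemma 4.1.** *For either norm of $A$ and $0\le u\le n/3$, we have $V(u)=2u+O(\varepsilon^2n)$.*

We start with a result of Kemperman [Kem] and recall its proof.

**Lemma 4.2.** *For finite nonempty $P,Q\subseteq G$, there is a finite subgroup $H$ such that $PQ$ contains a coset of $H$ and $|PQ|\ge|P|+|Q|-|H|$.*

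*Proof.* Among nonempty sets $P',Q'$ with $P'Q'\subseteq PQ$, maximise $|P'|+|Q'|$ and then $|P'|$. Translate $P,P'$ on the left and $Q,Q'$ on the right so that $1\in H:=P'\cap Q'$.

For $h\in H$, the pairs $(P'\cup P'h,\,Q'\cap h^{-1}Q')$ and $(P'\cap P'h^{-1},\,Q'\cup hQ')$ are also eligible. They change $|P'|+|Q'|$ by opposite amounts, so maximality forces $P'h=P'$ and $hQ'=Q'$. Hence $H$ is closed under products and is a subgroup. Finally, $PQ\supseteq P'\cup Q'\supseteq H$. ∎

Call $Y$ *tame* if $1\le|Y|\le3n/2$ and $Y$ lies in the union of three right translates of $A$ or $A^{-1}$. Put $w=3cn/\theta=3\theta^4n$.

**Lemma 4.3.** *Let $\nu$ be a norm of a tame set $Y$ of size $m$.*

*(a) If $P,Q\ne\emptyset$, $|PQ|\le3n$ and $\nu\le(1-\theta)m$ on $PQ$, then $|PQ|\ge|P|+|Q|-w$.*

*(b) $I(x)\le(1+3\theta)x^2+wx$ for $0\le x\le m$.*

*Proof.* (a) Take $H$ from Lemma 4.2, and let $Z\subseteq PQ$ be a coset of $H$. Then $|H|\le3n$. If $\nu$ is the left norm, aperiodicity gives
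$$\theta m|H|\le\sum_{z\in Z}|zY\cap Y|=\sum_{y\in Y}|Zy\cap Y|\le3cnm.$$
So $|H|\le w$. The right norm is treated in the same way.

(b) Let $M$ be the supremum of all $u\in[0,(1-\theta)m]$ with $V(u)\le3n$, and let $M=0$ if there are none. We first show that $I(x)\le(1+3\theta)x^2$ for $M\le x\le m$. If $M=(1-\theta)m$, this follows from $I(x)\le m^2$. Otherwise $V>2m$ on $(M,m)$, so $I(x)\le m^2-2m(m-x)\le x^2$.

Now put $W=V-w$ and $F(x)=I(x)-wx$. Applying (a) to two balls gives $W(x)\ge W(u)+W(x-u)$ for $0\le u\le x<M$. Integrating over $u$ gives $xW(x)\ge2F(x)$. Since $F'=W$ almost everywhere, $F(x)/x^2$ is nondecreasing on $(0,M]$. Its value at $M$ is at most $1+3\theta$, which proves (b) for $x\le M$. ∎

*Proof of Key Lemma 4.1.* Apply Key Lemma 3.1 with $t=\theta^3n$. This gives $A'$ and $X$ with $\theta^3n\le|X|\le\theta n$.

Consider first the right norm $\nu$ of $A'$. For $x,x'\in X$,
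$$\nu(xx'^{-1})=|A'x\setminus A'x'|\le|A'X|-n\le|X|+cn=:\tau.\tag{4.2}$$
Lemma 4.3(a), applied to $X$ and $X^{-1}$, gives $V(\tau)\ge\min\{3n,\,2|X|-w\}$. Applying it repeatedly to balls gives
$$V(j\tau)\ge\min\{3n,\ j(2|X|-2w)\}\qquad\text{whenever }j\tau\le(1-\theta)n.$$
We have $(2|X|-2w)/\tau=2-O(\theta)$ and $\tau=O(\theta n)$. Hence $V(u)\ge2u-O(\theta n)$ for all $u<n$. By (4.1),
$$E(A)\ge\tfrac23n^3-O(\theta n^3).$$

Now let $\nu$ be either norm of $A$. Then $\int_0^nI(x)\,dx\ge n^3/3-O(\theta n^3)$, while $I(x)\le x^2+O(\theta n^2)$ by Lemma 4.3(b). Therefore
$$\int_0^n|I(x)-x^2|\,dx=O(\theta n^3).$$
By (4.1), the function $I(x)-x^2$ is $2n$-Lipschitz on $[0,n/2]$. So it is $O(\sqrt\theta\,n^2)=O(\varepsilon^4n^2)$ on that interval.

Put $a=\varepsilon^2n$. Since $V$ is nondecreasing, for $a\le u\le n/3$ we have
$$\frac{I(u)-I(u-a)}a\le V(u)\le\frac{I(u+a)-I(u)}a.$$
Both bounds equal $2u+O(\varepsilon^2n)$. The case $u<a$ follows by monotonicity. ∎

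Aperiodicity and Key Lemma 4.1 pass from $A$ to $A^{-1}$. Hence the next two sections apply to $A^{-1}$ as well.

## 5. The 3D Corner Lemma for translates

Write $\|g\|=|Ag\setminus A|$ and $D(u)=\{g:\|g\|\le u\}$. Then
$$d(x,y):=\|x^{-1}y\|=|Ax^{-1}\setminus Ay^{-1}|$$
is a left-invariant pseudometric on $G$. We show that it is locally almost linear.

**Key Lemma 5.1.** *Any three elements at pairwise distance at most $n/4$ can be named $x,y,z$ so that*
$$d(x,y)+d(y,z)\le d(x,z)+2s.$$

Let $S=\{g:|gA\setminus A|\le s\}$, and consider the graph on $G$ that joins $z$ to $gz$ for $g\in S\setminus\{1\}$. The number of edges leaving a finite set $Y$ is
$$\partial Y=\sum_{g\in S}|gY\setminus Y|.$$
It is invariant under right translation of $Y$.

**Lemma 5.2.** *We have $\partial A\le(1+O(\varepsilon))s^2$. Every tame set $Y$ with $|Y|\ge s$ satisfies $\partial Y\ge(1-O(\varepsilon))s^2$.*

*Proof.* Let $I_Y$ be the function $I$ for the left norm of $Y$. Then $\partial Y\ge s|S|-I_Y(s)$, with equality for $Y=A$. Key Lemma 4.1 gives $|S|=(2+O(\varepsilon))s$ and $I_A(s)=(1+O(\varepsilon))s^2$. Lemma 4.3(b) gives $I_Y(s)\le(1+O(\varepsilon))s^2$. ∎

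*Proof of Key Lemma 5.1.* Let $A_1,A_2,A_3$ be the three corresponding right translates of $A$. Their Venn diagram has eight *corners*, indexed by the vertices of the cube $\{0,1\}^3$. Let $\mathcal R$ be one of the two parity classes of corners. Then
$$\sum_{Y\in\mathcal R}\partial Y\le\partial A_1+\partial A_2+\partial A_3,\tag{5.1}$$
where $\partial$ of the outer corner $000$ means $\partial(A_1\cup A_2\cup A_3)$. Indeed, an edge between adjacent corners is counted once on each side. An edge between other distinct corners is counted at most twice on the left and at least twice on the right.

The union of the $A_i$ has between $n$ and $3n/2$ elements, and their intersection has at least $n/2$. So Lemma 5.2 applies to both. If the other three corners in $\mathcal R$ had size at least $s$, then (5.1) would give $4-O(\varepsilon)\le3+O(\varepsilon)$, which is false.

Let $\alpha_i$ count the elements lying only in $A_i$, and let $\beta_i$ count those lying in the other two sets but not in $A_i$. The two parity classes give $\min_i\alpha_i<s$ and $\min_i\beta_i<s$.

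Since the $A_i$ have equal size, $\alpha_i-\beta_i$ does not depend on $i$. So one index, say $2$, attains both minima. Then
$$|A_1\setminus A_2|+|A_2\setminus A_3|=(\alpha_1+\beta_2)+(\alpha_2+\beta_3)=|A_1\setminus A_3|+\alpha_2+\beta_2,$$
and $\alpha_2+\beta_2<2s$. ∎

## 6. From local lines to a covering

Put $R=n/1000$. Let $\mathrm{Isom}(\mathbb Z)$ be the group of maps $t\mapsto\pm t+b$ with $b\in\mathbb Z$. The *position* of $\hat x=(x,\psi)\in G\times\mathrm{Isom}(\mathbb Z)$ is $\operatorname{pos}\hat x=\psi(0)$. Note that
$$|\operatorname{pos}(\hat x\hat y)-\operatorname{pos}\hat x|=|\operatorname{pos}\hat y|.\tag{6.1}$$

**Key Lemma 6.1.** *There is a subgroup $\hat G\le G\times\mathrm{Isom}(\mathbb Z)$ with the following properties.*

*(a) The elements with $|\operatorname{pos}|\le R/3$ project bijectively onto a set $T\supseteq D(R/4)$. The lifts $\hat g,\hat h$ of $g,h\in T$ satisfy $|\operatorname{pos}\hat g-\operatorname{pos}\hat h|=d(g,h)+O(s)$.*

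*(b) The projection to $\mathrm{Isom}(\mathbb Z)$ has a finite kernel $\hat N$. The translations in its image form a subgroup of index $e\le2$, generated by $t\mapsto t+\mu$ for some $\mu\ge1$. Both $\mu$ and $e|\hat N|$ are $O(s)$. Every interval of length $u$ contains the positions of $(1+O(\varepsilon))u+O(s)$ elements.*

*(c) The projection to $G$ has an image $L$ with $|L|>3n$. Its kernel is trivial (put $\Lambda=\infty$), or is generated by $(1,\,t\mapsto t+\Lambda)$ with $\Lambda>2n$.*

### 6.1. An approximate chart

By Key Lemma 4.1, for every $u\in[0,n/4]$ some element has norm in $(u,u+s]$.

**Lemma 6.2.** *There is a map $\varphi\colon D(n/40)\to\mathbb Z$ with $\varphi(1)=0$ and*
$$|\varphi(x)-\varphi(y)|=d(x,y)+O(s).\tag{6.2}$$
*Every interval $J\subseteq[-n/100,n/100]$ of length $u$ satisfies $|\varphi^{-1}(J)|=u+O(s)$.*

*Proof.* Choose $p$ with $n/8<\|p\|\le n/8+s$, and put $\varphi(x)=\|p\|-d(p,x)$. Apply Key Lemma 5.1 to $p$ and two elements $x,y\in D(n/40)$. The middle element is not $p$, since $d(x,p)+d(p,y)\ge n/5$ and $d(x,y)\le n/20$. This gives (6.2).

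Let $0\le u\le n/100$, and choose $y$ with $\|y\|=u/2+O(s)$. Then $\varphi(y)=\pm u/2+O(s)$. By (6.2), one of $\varphi^{-1}[0,u]$ and $\varphi^{-1}[-u,0]$ lies between two balls about $y$ of radius $u/2+O(s)$. So it has $u+O(s)$ elements.

In the same way, $\varphi^{-1}[-u,u]$ has $2u+O(s)$ elements and $\varphi^{-1}(0)$ has $O(s)$. Hence the other set also has $u+O(s)$ elements. General intervals follow by addition and subtraction. ∎

### 6.2. An exact local homomorphism

**Lemma 6.3.** *There is a map $\pi\colon D(R)\to\mathrm{Isom}(\mathbb Z)$ such that $\pi(g)(0)=\varphi(g)+O(s)$, and $\pi(gh)=\pi(g)\pi(h)$ whenever $g,h,gh\in D(R)$.*

*Proof.* Fix $q$ with $\|q\|=n/100+O(s)$. We first show that each $g\in D(R)$ has a sign $\sigma(g)\in\{\pm1\}$ with
$$\varphi(gy)=\varphi(g)+\sigma(g)\varphi(y)+O(s)\qquad\text{for all }y\in D(n/80).\tag{6.3}$$
By (6.2) and left-invariance, we can choose the sign so that this holds for $y=q$. For any other $y$, put $a=\varphi(y)$ and $a'=\sigma(g)(\varphi(gy)-\varphi(g))$. Then
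$$|a'|=|a|+O(s)\qquad\text{and}\qquad|a'-\varphi(q)|=|a-\varphi(q)|+O(s).$$
If $a'=-a+O(s)$, the second relation forces $a=O(s)$. So $a'=a+O(s)$ in every case, which proves (6.3).

Let $g,h,gh\in D(R)$. Computing $\varphi(ghq)$ from (6.3) in two ways gives $\sigma(gh)=\sigma(g)\sigma(h)$.

Put $\operatorname{sg}(y)=1$ if $\varphi(y)\ge0$, and $\operatorname{sg}(y)=-1$ otherwise. For $g\in D(R)$ and $y\in D(10R)$, define
$$f_g(y)=\tfrac12\bigl(\operatorname{sg}(y)-\sigma(g)\operatorname{sg}(g^{-1}y)\bigr),\qquad\chi(g)=\sum_{y\in D(10R)}f_g(y)\in\mathbb Z.$$
By (6.3), we have $\sigma(g)\varphi(g^{-1}y)=\varphi(y)-\varphi(g)+O(s)$. Suppose that $\varphi(y)$ is not within $O(s)$ of $0$ or of $\varphi(g)$. Then $f_g(y)$ is the sign of $\varphi(g)$ if $\varphi(y)$ lies between $0$ and $\varphi(g)$, and it is zero otherwise. So $f_g$ is supported in $D(2R)$, and Lemma 6.2 gives $\chi(g)=\varphi(g)+O(s)$.

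For $g,h,gh\in D(R)$ and $y\in D(5R)$, we have the identity
$$f_{gh}(y)=f_g(y)+\sigma(g)f_h(g^{-1}y).$$
Sum it over $D(5R)$, which contains $D(2R)$ and $gD(2R)$. This gives $\chi(gh)=\chi(g)+\sigma(g)\chi(h)$ exactly. So $\pi(g)\colon t\mapsto\sigma(g)t+\chi(g)$ is as required. ∎

### 6.3. The covering construction

*Proof of Key Lemma 6.1.* Let $T=\{g\in D(R):|\chi(g)|\le R/3\}$. This set is symmetric, contains $D(R/4)$ and satisfies $T^2\subseteq D(R)$. Let $\hat G$ be generated by $\hat T=\{(g,\pi(g)):g\in T\}$.

(a) Take a shortest word $\hat g_1\cdots\hat g_j$ over $\hat T$ for an element outside $\hat T$, so that $j\ge2$. Let $p_0,\dots,p_j$ be the positions of its prefixes. By (6.1), we have $|p_i-p_{i-1}|\le R/3$.

Also $|p_{i+1}-p_{i-1}|>R/3$, since otherwise Lemma 6.3 would merge two letters into one. So all steps $p_i-p_{i-1}$ have the same sign, and $|p_j|>R/3$. Thus $\hat T$ consists of all elements with $|\operatorname{pos}|\le R/3$. The distance formula follows from (6.2).

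(b) The kernel $\hat N$ lies in $\hat T$, so it is finite. By (a) and Lemma 6.2, every subinterval of $[-R/3,R/3]$ of length $u$ contains the positions of $u+O(s)$ elements. In particular there are more than two positions. So the image in $\mathrm{Isom}(\mathbb Z)$ is infinite, and $\mu$ and $e$ are defined.

Every half-open interval of length $\mu$ contains at most two positions, and these belong to exactly $e|\hat N|$ elements. So $[0,\min\{\mu,R/3\})$ has an open subinterval of at least a third of its length that contains no position. This forces $\mu=O(s)$, and hence $e|\hat N|=O(s)$.

Counting the elements with position in $[0,R/3)$ now gives $e|\hat N|/\mu=1+O(\varepsilon)$. The count for all intervals follows by periodicity.

(c) By (a), the kernel has no nontrivial element with $|\operatorname{pos}|\le R/3$. If it contained a reflection, then a commutator of this reflection would be a translation by $2\mu\le R/3$ in the kernel. So the kernel consists of translations.

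Suppose that $|L|\le3n$. Since $T\subseteq L$, aperiodicity gives
$$|T|(n-R)\le\sum_{g\in T}|A\cap Ag|=\sum_{a\in A}|aT\cap A|\le cn^2.$$
This contradicts $|T|=2R/3+O(s)$. Finally, if $\Lambda$ is finite, then $|L|=e|\hat N|\Lambda/\mu$, and so $\Lambda>2n$. ∎

## 7. Folding back

**Key Lemma 7.1.** *If $A$ is aperiodic, then outcome (ii) holds.*

*Proof.* Apply Key Lemma 3.1 with $t=10^{-15}n$. Outcome (ii) is invariant under inversion. So, after replacing $A$ by $A^{-1}$ if necessary, we have a set $X$ with
$$10^{-15}n\le|X|\le10^{-4}n\qquad\text{and}\qquad|AX|\le|X|+k.$$
Take $\hat G$ from Key Lemma 6.1. For $\xi\le R/3$, let $\hat K_\xi$ be the set of its elements with $|\operatorname{pos}|\le\xi$, and let $K_\xi$ be the projection of $\hat K_\xi$ to $G$. Both sets are symmetric.

**Claim 1.** *After a right translation of $X$, there is $\xi=|X|/2+O(s)$ such that $K:=K_\xi$ contains $X$ and $|K\setminus X|=O(s)$.*

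Translate $X$ so that $1\in X$. As in (4.2), the set $X^{-1}$ has $d$-diameter at most $|X|+cn$. So it lies in $T$, and its positions span an interval of length at most $|X|+O(s)$.

Choose $y\in T$ whose position is within $O(s)$ of the midpoint of this interval. Then $\|xy\|=d(x^{-1},y)\le|X|/2+O(s)$ for all $x\in X$. Thus $Xy\subseteq K_\xi$ for a suitable $\xi=|X|/2+O(s)$, and $|K_\xi|=|X|+O(s)$. ◇

Give each left coset of $L$ its own copy of the circle $\mathbb R/\Lambda\mathbb Z$, or of $\mathbb R$ if $\Lambda=\infty$. Fix a representative $z$ of the coset, with $z=1$ for $L$. Place $zx$ at the position of any lift of $x\in L$.

By (6.1), the set $aK$ consists of the elements of $aL$ placed in the closed arc of radius $\xi$ around $a$.

**Claim 2.** *The arcs around the elements of $A$ have a connected union, of length $n+2\xi+O(s)$.*

Choose a minimal set $A_0\subseteq A$ with $A_0K=AK$. Of any three arcs through a common point, one is covered by the other two. So no element lies in three of the sets $aK$ with $a\in A_0$. Hence $|A_0|\le2|AX|/|X|=O(1)$, and
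$$|AK|\le|AX|+|A_0|\,|K\setminus X|\le n+2\xi+O(s).\tag{7.1}$$
In particular $|AK|<|L|$, so the arcs do not cover any whole circle.

Let their union have $j$ components, of lengths $u_i+2\xi$. Here $u_i$ is the length spanned by the elements of $A$ in the $i$th component. Each component carries at least $|K|$ elements of $AK$, so $j=O(1)$. By Key Lemma 6.1(b), the lengths are $O(n)$ and
$$|AK|=\sum_iu_i+2\xi j+O(s),\qquad n\le\sum_iu_i+O(s).$$
Since $2\xi$ is at least a fixed multiple of $n$, comparison with (7.1) gives $j=1$ and $u_1=n+O(s)$. ◇

So $A$ lies in one left coset of $L$. As $A$ contains $1$ and generates $G$, we have $L=G$.

Lift the arc from Claim 2 to an interval of $\mathbb R$. This lifts $A$ to a set $\hat A\subseteq\hat G$ whose positions span an interval $J$ of length $n+O(s)$. The set $\hat A$ misses only $O(s)$ of the elements with position in $J$.

Let $\hat X\subseteq\hat K_\xi$ be the lift of $X$. The positions of $\hat A\hat X$ span less than $\Lambda$, so
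$$|\hat A\hat X|=|AX|\le|X|+k.\tag{7.2}$$

**Claim 3.** *Every $\hat z\in\hat G$ with position in $J$ lies in $\hat A\hat X$.*

At least $\xi-O(s)$ elements of $\hat z\hat K_\xi$ have position in $J$. Only $O(s)$ of them lie outside $\hat A$, and only $O(s)$ lie outside $\hat z\hat X^{-1}$. So $\hat z\hat X^{-1}$ meets $\hat A$. ◇

Let $\hat G^+$ be the preimage of the translations, a subgroup of index $e$. Choose $\hat a,\hat a'\in\hat A$ in the same coset of $\hat G^+$ such that $\operatorname{pos}\hat a'-\operatorname{pos}\hat a=\ell\mu$ is maximum. We have $\ell\ge1$, because $n>e|\hat N|$.

Left multiplication by $\hat h=\hat a'\hat a^{-1}$ increases every position by $\ell\mu$. So it has exactly $e\ell|\hat N|$ orbits on $\hat G$, all infinite. Each orbit $\Omega$ has an element with position in $J$, and so it meets $\hat A\hat X$ by Claim 3.

If $\Omega$ meets $\hat a\hat X$, then $\hat a\hat X\cup\hat h\hat a\hat X\subseteq\hat A\hat X$ contains at least $|\Omega\cap\hat a\hat X|+1$ elements of $\Omega$. Thus every orbit satisfies
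$$|\Omega\cap\hat A\hat X|\ge|\Omega\cap\hat a\hat X|+1.$$
Summing over the orbits and using (7.2) gives $e\ell|\hat N|\le k$.

Let $\hat g\in\hat G$ act on $\mathbb Z$ as translation by $\mu$. By the choice of $\ell$, the part of $\hat A$ in each coset of $\hat G^+$ lies in a set $\{1,\hat g,\dots,\hat g^\ell\}\hat N\hat x$.

Project to $G$. The image $N$ of $\hat N$ is a normal subgroup of the same order. The quotient $G/N$ is the image of $\hat G$ in $\mathrm{Isom}(\mathbb Z)$, taken modulo translation by $\Lambda$ if $\Lambda$ is finite. It is cyclic if $e=1$ and dihedral if $e=2$, and the image of $\hat g$ generates its rotations. This is outcome (ii). ∎

## 8. Proofs of the main results

*Proof of Theorem 1.2.* Combine Corollary 3.2 and Key Lemma 7.1. The proof imposes finitely many effective upper bounds on $\varepsilon$. So $c=\varepsilon^{40}$ and $C=10^5/c$ are effective. ∎

*Proof of Theorem 1.1.* Put $n=|A|$, pick $a\in A$, and let $A_1=Aa^{-1}$. This set contains $1$ and generates $G$. If $|G|\le3n$, then (i) holds, so assume that $|G|>3n$.

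We have $A^2=A_1(aA)$. Split $aA$ along the right cosets of $G$. The products of $A_1$ with the parts are disjoint and have at least $n$ elements each, so there are at most two parts.

Let $B$ be a largest part, translated into $G$. Then
$$|B|\ge n/2,\qquad|A_1B|-|B|\le|A^2|-n,\qquad|G\setminus A_1B|\ge n/2.$$
Apply Theorem 1.2 to $A_1$ and $B$, and translate its conclusion by $a$. ∎

*Proof of Corollary 1.3.* (a) After inverting and translating, we may assume that $|A|\le|B|$ and $1\in A$. If $B$ met two right cosets of $\langle A\rangle$, then Lemma 4.2 would give $|AB|\ge|B|+2|A|-2$, against the hypothesis.

So we may assume that $B\subseteq\langle A\rangle$, and Theorem 1.2 applies in this infinite group. It has no nontrivial finite subgroups, so (i) would give $|A|\le C$. Hence (ii) holds with $N$ trivial. Since dihedral groups have torsion, $\langle A\rangle$ is cyclic.

(b) The lower bound is in [BPS]. For the upper bound, let $r\ge1$. Suppose that $A$ lies in no left coset of a cyclic subgroup and that $|AB|\le|A|+|B|+r$. By (a), we have $\min\{|A|,|B|\}=O(r)$. We may assume that $|A|=O(r)$, so that $b:=|AB|-|B|=O(r)$.

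We finish with the averaging argument of Coulhon and Saloff-Coste [CS]. Translate $A$ so that $1\in A$, and put $U=A\cup A^{-1}$ and $j=\lfloor|B|/(2b)\rfloor$. Every $g\in U^j$ satisfies $|gB\setminus B|\le jb\le|B|/2$. So $|U^j|\le2|B|$ by (2.1).

Wilkie and van den Dries [WD] proved that $\langle U\rangle$ is virtually cyclic if $|U^i\setminus U^{i-1}|\le i$ for some $i\ge1$. A torsion-free virtually cyclic group is cyclic, and $\langle U\rangle$ is not cyclic. Hence $|U^j|\ge j^2/2$, and so $j\le2\sqrt{|B|}$. It follows that $|B|\le2b(j+1)\le6b\sqrt{|B|}$, and therefore $|B|\le36b^2=O(r^2)$. ∎
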